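# The Richardson–Lucy (EM) iteration converges strongly and is minimax optimal when stopped early

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Richardson–Lucy or EM iteration is the standard method for ill-posed equations with nonnegative solutions. Its infinite-dimensional theory has been limited to convergence of residuals and weak convergence. We prove that the iterates converge in $L^1$ and in relative entropy, without assuming uniqueness, smoothness or boundedness of the iterates, and that the discrepancy principle makes the iteration a regularization method. For smoothing operators on the torus, we prove that the unmodified iteration, stopped early, attains the optimal rates for every Sobolev smoothness, both for deterministic noise and for raw photon counts. Classical source conditions, in contrast, imply no rate at all.

## 1. Introduction

Let $X,Y$ be probability spaces and let $A:L^1(X)\to L^1(Y)$ be a positive linear operator that preserves integrals. "Density" means probability density. We want to recover a density $z$ from data $\nu$ approximating $y=Az$. Here $\nu$ is a density or, if $A$ has a continuous kernel, any probability measure. The Richardson–Lucy iteration [Ri, Lu], called ML-EM in tomography [VSK], is
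$$u_0=1,\qquad u_{k+1}=u_kg_k,\qquad g_k=A^*(\nu/y_k),\qquad y_k=Au_k, \tag{1}$$
with $0/0=0$. A general starting density can be absorbed into the measure on $X$.

Write $D(f|g)=\int (f\log(f/g)-f+g)$, and set
$$D_k=D(y|y_k),\qquad E_k=D(z|u_k).$$
We always assume $D(z|1)<\infty$. Recall that $\|\sqrt f-\sqrt g\|_2^2\le D(f|g)$, and that $\|f-g\|_1^2\le2D(f|g)$ for densities. For functions bounded above and away from zero, $D(f|g)\asymp\|f-g\|_2^2$.

### Previous results

In finite dimensions the iterates converge [CT, VSK]. In infinite dimensions, with exact data, $E_k$ decreases and $D_k=O(1/k)$ [CT, MS, AKL]. For kernels bounded above and away from zero, Resmerita, Engl and Iusem [REI] obtained weak subsequential convergence, also for noisy data, *assuming* that the iterates stay bounded in a space $L^p$ with $p>1$. See also [HLR] and the survey [CKR].

For finitely many detectors, Pouchol and Verdier [PV] study the weak cluster points. The preprint [CMW] asserts in passing that uniqueness implies strong convergence, but its argument shows only that $E_k$ has a limit. The recent paper [MES] compares early iterates with a penalized likelihood on a finite grid at high noise. I know of no earlier convergence rate for the reconstruction error of (1) in an infinite-dimensional ill-posed problem.

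Burger, Resmerita and Benning [BRB] studied a different multiplicative scheme, the entropic Landweber method, and compared it numerically with (1). They proved weak convergence, and rates under a source condition. Jin [J] treats this scheme as a dual gradient method, with strong convergence and rates under the discrepancy principle. These arguments use that $\log u_k$ lies in the range of $A^*$, up to a constant. This fails for (1).

### New results

The first two theorems hold under either of the following hypotheses.

- **(H1)** There is a constant $R$ with $y\le R\,Au$ for every density $u$.
- **(H2)** $X,Y$ are compact metric spaces, the measure on $Y$ has full support, $A$ has a continuous kernel, and $y>0$ everywhere.

Hypothesis (H1) contains the setting of [REI]. It also covers any operator, such as the Radon transform, mixed with a positive fraction of uniform scatter, provided $y$ is bounded. Hypothesis (H2) allows kernels with zeros and finitely many detectors.

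**Theorem 1 (strong convergence).** Let $\nu=y$ and assume (H1) or (H2). Then $R=\sup_k\|y/y_k\|_\infty$ is finite, and $u_k$ converges in $L^1$ to a solution $u^\dagger$ of $Au=y$. Moreover,
$$\sum_{i\ge k}D_i\le D(u^\dagger|u_k)\le 8R\sum_{i\ge k}D_i\longrightarrow0 .$$

For a density $\nu=y^\delta$ with $D(y^\delta|y)\le\delta^2$, fix any $\tau>1$. The discrepancy principle stops at
$$k_\delta=\min\{k: D(y^\delta|y_k)\le\tau\delta^2\}.$$

**Theorem 2 (regularization).** Assume (H1) or (H2). Suppose that $y$, $A1$ and $A^*y^\delta$ are bounded above and away from zero, uniformly for small $\delta$; this is automatic under (H2). Then $k_\delta<\infty$, and $u_{k_\delta}\to u^\dagger$ in $L^1$ as $\delta\to0$. The same convergence holds for any stopping index with $k\to\infty$ and $k\delta^2\to0$.

Under (H2) it also holds for probability measures $\nu\to y$ weakly, provided $k\to\infty$ and $k\|A^*(\nu/y)-1\|_\infty\to0$.

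For the rates, let $X=Y=\mathbb T^d$. We consider a mildly and a severely ill-posed case.

- **(M)** For some $b>d$, $A$ is an isomorphism of Sobolev spaces $H^r\to H^{r+b}$ for every real $r$.
- **(S)** $Au=p*u$, where $ce^{-C|j|^b}\le|\hat p(j)|\le Ce^{-c|j|^b}$ for some $b>0$.

Case (M) includes convolution with the periodized, normalized kernel $e^{-|x|}$, and it allows space-variant blur. Case (S) includes Gaussian blur. For arbitrary $s>0$ and $L>1$, let
$$\mathcal Z=\{z\text{ a density}:\ L^{-1}\le z\le L,\ \|z\|_{H^s}\le L\}.$$

**Theorem 3 (optimal deterministic rates).** For small $\delta$, uniformly over $z\in\mathcal Z$ and $D(y^\delta|y)\le\delta^2$,
$$\|u_{k_\delta}-z\|_1\le\sqrt{2E_{k_\delta}}\le C\begin{cases}\delta^{s/(s+b)}&\text{in case (M)},\\ (\log(1/\delta))^{-s/b}&\text{in case (S)}.\end{cases}$$
No method has a better order of worst-case $L^1$ error.

Next let $\nu$ be the empirical measure of $N$ independent points with density $y$. This is Poisson data conditioned on the total count. The data are neither binned nor smoothed.

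**Theorem 4 (minimax rates).** The following hold uniformly over $z\in\mathcal Z$, for large $N$.

(a) In case (M), with $n=\lceil N^{2b/(2s+2b+d)}\rceil$,
$$\mathbb E\|u_n-z\|_1^2\le CN^{-2s/(2s+2b+d)}.$$

(b) In case (M), let $\nu'$ be an independent copy of $\nu$. Let $\hat k$ minimize
$$-\int\log y_k\,d\nu'+k^{d/(2b)}/N\qquad\text{over }0\le k\le N .$$
This rule uses neither $s$ nor $L$, and $u_{\hat k}$ satisfies the bound in (a).

(c) In case (S), fix $0<\alpha<1/2$. For every $n\in[N^\alpha,N^{1-\alpha}]$,
$$\mathbb E\|u_n-z\|_1^2\le C(\log N)^{-2s/b}.$$

No estimator has a better order of worst-case risk.

These are the classical minimax rates for deconvolution [F]. What is new is that (1) attains them. Stopping EM by cross-validation was proposed in [Co].

**Proposition 5 (source conditions give no rate).** Let $z\propto e^{\cos2\pi x}$ on $\mathbb T$, and let $\epsilon_k\downarrow0$ be any positive sequence. There is an injective convolution operator $A$, with a strictly positive analytic kernel, such that $\log z$ lies in the range of $(A^*A)^\mu$ for every $\mu>0$, but the exact-data iterates satisfy $\sup_k\|u_k-z\|_1/\epsilon_k=\infty$.

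For the same problem, the entropic Landweber method has error $O(k^{-1/2})$ [BRB]. So some hypothesis on the operator, such as (M) or (S), is needed for (1). Theorems 3 and 4 do not cover $b\le d$ or solutions with zeros.

## 2. Strong convergence and regularization

Put
$$\ell(u)=\int\log\frac{y}{Au}\,d\nu,\qquad \tilde g=A^*(\nu/y),\qquad\tilde z=z\tilde g .$$
If $\nu=y$, then $\tilde z=z$ and $\ell(u_k)=D_k$. The following lemma is essentially due to Csiszár and Tusnády [CT].

**Lemma 6.** Suppose that $\nu=y$ and (H1) holds, or that $y$, $A1$ and $A^*\nu$ are bounded above and away from zero. Then
$$\ell(u_{k+1})\le\ell(u_k)\le D(\tilde z|u_k)-D(\tilde z|u_{k+1}).\tag{2}$$
In particular, $(k+1)\ell(u_k)\le D(\tilde z|1)$.

*Proof.* In the first case $y/y_k$ and $g_k$ are bounded above. In the second case, by induction, each is bounded above and away from zero. So the integrals below are defined.

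Apply Jensen's inequality to the averaging operators $f\mapsto A(u_kf)/y_k$ and $f\mapsto A^*(f\nu/y)/\tilde g$. This gives
$$\ell(u_k)-\ell(u_{k+1})=\int\log\frac{A(u_kg_k)}{y_k}\,d\nu\ge\int u_kg_k\log g_k\ge0,$$
$$\int\tilde z\log\frac{g_k}{\tilde g}\ge\int z\,A^*\Big(\frac\nu y\log\frac y{y_k}\Big)=\ell(u_k).$$
Since $\int\tilde z\log\tilde g=D(\tilde z|z)\ge0$, we obtain (2). ∎

**Proof of Theorem 1.** By (2), $D_k$ is nonincreasing and summable. Under (H2) the functions $y_k$ are equicontinuous and converge to $y$ in $L^1$, hence uniformly. Each is strictly positive. So $R<\infty$ under either hypothesis.

Let $n>k$. Since $\log g\le g-1$ and $\int u_k(g_k-1)=0$,
$$\int u_n\log g_k\le\int(u_n-u_k)(g_k-1)=\int(y_n-y_k)\Big(\frac y{y_k}-1\Big).$$
Put $\Delta=\sqrt{y_n}-\sqrt{y_k}$. Then $y_n-y_k=2\sqrt{y_k}\,\Delta+\Delta^2$ and $\|\Delta\|_2\le\sqrt{D_n}+\sqrt{D_k}\le2\sqrt{D_k}$. Also,
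$$\sqrt{y_k}\,|y/y_k-1|\le(1+\sqrt R)\,|\sqrt y-\sqrt{y_k}|.$$
Therefore
$$\int u_n\log g_k\le4(1+\sqrt R)D_k+4(R-1)D_k\le8RD_k.$$
Summing over $m\le k<n$ gives
$$D(u_n|u_m)\le8R\sum_{k=m}^{n-1}D_k .$$

Thus $(u_n)$ is Cauchy in $L^1$. Its limit $u^\dagger$ solves $Au=y$ because $D_n\to0$. Fatou's lemma gives the upper bound on $D(u^\dagger|u_m)$. The lower bound follows from (2) with $z=u^\dagger$. ∎

The idea of comparing two iterates through their residuals comes from the Landweber analysis of [HNS], as does the passage to noisy data below.

**Proof of Theorem 2.** Let $\bar u_k$ denote the exact-data iterates. By Theorem 1 we may take $z=u^\dagger$.

For $\nu=y^\delta$ we have $\ell(u_k)=D(y^\delta|y_k)-D(y^\delta|y)$. Hence $\ell(u_k)\ge-\delta^2$ always, and
$$\ell(u_k)>(\tau-1)\delta^2\qquad(k<k_\delta).\tag{3}$$
Lemma 6 now shows that $k_\delta<\infty$. For general $\nu$,
$$-\ell(u_k)\le\int(y_k/y-1)\,d\nu\le\|\tilde g-1\|_\infty.$$
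So under each of the three stopping rules, if the stopping index $k$ is at least $m$, then (2) gives
$$D(\tilde z|u_k)\le D(\tilde z|u_m)+o(1).\tag{4}$$

For fixed $m$, the functions $u_m$ and $\tilde g$ are uniformly bounded above and away from zero. By induction on $m$, they converge in $L^1$ to $\bar u_m$ and $1$. For $\nu=y^\delta$ this uses that $A^*$ is bounded on $L^1$, which holds because $A1$ is bounded. Under (H2) the convergence is uniform, by equicontinuity. Dominated convergence yields $D(\tilde z|u_m)\to D(u^\dagger|\bar u_m)$ and $\tilde z\to u^\dagger$ in $L^1$.

Along any sequence on which $k\to\infty$, (4) and Theorem 1 therefore give $u_k\to u^\dagger$. Along a sequence on which $k_\delta=m$ is constant, the stopping criterion gives $A\bar u_m=y$. Then $\bar u_m$ is a fixed point of the exact iteration, so $u_m\to\bar u_m=u^\dagger$. ∎

## 3. The main estimate

From now on (M) or (S) holds and $z\in\mathcal Z$. Constants depend only on $A,d,s,L$, and on $\tau$ or $\alpha$ where these occur.

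We use standard facts about Sobolev spaces [BCD, §2.8]. Let $r\ge0$, and let $\Phi$ be smooth on a fixed compact interval containing $0$ and the range of $f$.

- If $\Phi(0)=0$, then $\|\Phi(f)\|_{H^r}\le C\|f\|_{H^r}$.
- If also $\Phi'(0)=0$, then
$$\|\Phi(f)\|_{H^r}\le C\|f\|_\infty\|f\|_{H^r}.\tag{5}$$
- For $r>d/2$, $H^r$ is a Banach algebra whose elements are multipliers on $H^{r'}$ for $0\le r'\le r$.

Fix $t>d/2$, with $t<b-d/2$ in case (M). The kernel $a_x=A\delta_x$ is a Hölder continuous function of $x$ with values in $H^t$. Thus $\|Au\|_{H^t}\le C$ for all densities $u$.

We also have $A1\ge c$, and hence $y\ge c$. In case (S) this holds because $A1=1$. In case (M), a zero of $A1$ would be a common zero of all $Au$, contradicting surjectivity.

**Lemma 7.** There are $c_0,\gamma>0$ with the following property. If $\eta=\|\nu-y\|_{H^{-t}}$ is small enough, then for all $k$,
$$\|\tilde g-1\|_\infty\le C\eta,\qquad y_k\ge c_0,\qquad\|y_k-y\|_\infty\le C\Big(\frac1{k+1}+\eta\Big)^{2\gamma}.$$

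*Proof.* The first bound holds because $a_x/y$ is bounded in $H^t$. So Lemma 6 applies and gives $\ell(u_k)\le C/(k+1)$.

The function $f=\log\frac{2y}{y+y_k}$ is bounded in $H^t$, and $f\le\frac12\log(y/y_k)$. Hence
$$c\|y_k-y\|_2^2\le D\Big(y\,\Big|\,\frac{y+y_k}2\Big)=\int fy\le\tfrac12\ell(u_k)+C\eta .$$
Interpolation between $L^2$ and $H^t$ gives the third bound.

For small $\eta$, this implies $y_k\ge\frac12\min y$ beyond a fixed index. For the finitely many earlier indices, use $g_k\ge\tilde g\min(y/y_k)\ge c$. ∎

We may assume $c_0\le\min y$. Let $U$ be the convex set of densities $u$ with $Au\ge c_0$. Let $\mathcal H=A^*L^2$ be the Hilbert space with norm
$$\|A^*w\|_{\mathcal H}^2=\int w^2y .$$
It embeds in $L^\infty$. In case (M) it equals $H^b$, with equivalent norms.

The next definition covers both of our noise models.

**Definition.** The data $\nu$ are *$(n,\varepsilon)$-accurate* if $\|\nu-y\|_{H^{-t}}\le\varepsilon/\sqrt n$ and, for every $u\in U$, the function $\zeta(u)=A^*\big((\nu-y)/Au\big)$ splits as $\zeta'+\zeta''$ with
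$$\|\zeta'\|_{\mathcal H}\le\frac\varepsilon{\sqrt n},\qquad\|\zeta''\|_2\le\frac\varepsilon n,\qquad\|\zeta''\|_\infty\le\frac{\sqrt\varepsilon}n .$$

For $n\ge2$, put $\beta_n=n^{-s/(2b)}$ in case (M) and $\beta_n=(\log n)^{-s/b}$ in case (S).

**Proposition 8.** There is $\varepsilon_0>0$ with the following property. If $\nu$ is $(n,\varepsilon)$-accurate and $\beta_n\le\varepsilon\le\varepsilon_0$, then
$$D_n\le C\varepsilon^2/n,\qquad E_k\le C(\varepsilon^2+nD_k)\quad(0\le k\le n).$$
In particular, $E_n\le C\varepsilon^2$.

The central point of the proof is that $\log u_k$ performs gradient descent on $\phi\mapsto D(z|e^\phi)$ in $\mathcal H$, up to errors that the residuals control. Without these errors, it is the dual gradient method of [J].

*Proof.* We take $\varepsilon_0$ as small as needed. Since $\beta_n\le\varepsilon_0$, this also makes $n$ as large as needed. By Lemma 7, $u_k\in U$ and
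$$\|y_k-y\|_\infty\le C(k+1)^{-\gamma}\qquad(k\le n).\tag{6}$$
Put
$$\sigma=\varepsilon/\sqrt n,\qquad F_k=E_k+\varepsilon^2,\qquad h_k=A^*(y/y_k-1),\qquad\zeta_k=\zeta(u_k).$$
Then $g_k=1+h_k+\zeta_k$. We have $c\le1+h_k\le C$ and $\|h_k\|_{\mathcal H}\le C\sqrt{D_k}$. Also $\|\zeta_k\|_2\le C\sigma$, and both parts of $\zeta_k$ are uniformly small.

### Step 1: approximate monotonicity

Let $v\in U$. Pair $u_k-z$ with the two parts of $\zeta(v)$. For the second part, write
$$u_k-z=2\sqrt z(\sqrt{u_k}-\sqrt z)+(\sqrt{u_k}-\sqrt z)^2.$$
This gives
$$|\langle u_k-z,\zeta(v)\rangle|\le C\sigma\sqrt{D_k}+CF_k/n.\tag{7}$$

Now $E_k-E_{k+1}=\int z\log g_k$, and pointwise
$$\log g_k=\log(1+h_k)+\zeta_k+O(|h_k\zeta_k|+\zeta_k^2).$$
By Jensen's inequality and $\log(1+h)\le h$,
$$D_k\le\int z\log(1+h_k)\le\int\frac{(y-y_k)^2}{y_k}\le CD_k.$$
Since $\langle u_k,\zeta_k\rangle=0$, estimate (7) bounds $\int z\zeta_k$. Young's inequality now yields
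$$\tfrac12D_k-CF_k/n\le F_k-F_{k+1}\le CD_k+CF_k/n.\tag{8}$$

Furthermore,
$$D_k-\ell(u_k)=\int_0^1\big\langle u_k-z,\zeta\big(z+\lambda(u_k-z)\big)\big\rangle\,d\lambda .$$
So (7) gives $|D_k-\ell(u_k)|\le\frac12D_k+CF_k/n$.

Iterate the first inequality in (8), and use that $\ell(u_k)$ is nonincreasing. For $k\le i\le n$ we obtain
$$F_i+\sum_{j=k}^{i-1}D_j\le CF_k,\qquad D_i\le3D_k+CF_k/n.\tag{9}$$
In particular, $F_k\le C$ and $\sum_{k<n}D_k\le C$.

### Step 2: reduction to a decay estimate

It suffices to prove
$$F_k\le C\varepsilon^2(n/k)^{\max(1,s/b)}\qquad(1\le k\le n).\tag{10}$$

Indeed, (9) and (10) give $\sum_{n/2\le k<n}D_k\le C\varepsilon^2$. So $D_k\le C\varepsilon^2/n$ for some $k\in[n/2,n)$, and then (9) gives $D_n\le C\varepsilon^2/n$.

For $k>n/2$, the claimed bound on $E_k$ follows from (10). For $k\le n/2$, put $i=k+\lceil\kappa n\rceil$ with a small constant $\kappa>0$. By (8) and (9),
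$$F_k-F_i\le C(i-k)(D_k+F_k/n)\le CnD_k+\tfrac12F_k .$$
Since $F_i\le C\varepsilon^2$ by (10), the claim follows.

### Step 3: proof of (10) when $K:=\sqrt n\,\varepsilon\ge1$

This covers case (S), and case (M) with $s\le b$. We need two approximation facts.

(i) There is $\theta\in\mathcal H$ with $\|\theta\|_{\mathcal H}\le CK$, $\|\theta\|_\infty\le C$ and $\|\theta-\log z\|_2\le C\varepsilon$.

(ii) For a fixed $m>d/2$, $\mathcal H$ embeds in $H^m$. Moreover, every $J\in H^m$ splits as $J'+J''$ with
$$\|J'\|_{\mathcal H}\le CK\|J\|_{H^m},\qquad\|J''\|_\infty\le C\varepsilon\|J\|_{H^m}.$$

To prove them, note that $\log z$ is bounded in $H^s\cap L^\infty$. Let $V_\Lambda$ be a smooth Fourier cutoff at frequency $\Lambda$; these operators are uniformly bounded on $L^\infty$.

In case (M), take $m=b$ and $J''=0$. Take $\theta=\log z$ if $s\ge b$. Otherwise take $\theta=V_\Lambda\log z$ with $\Lambda=n^{1/(2b)}$.

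In case (S), take $\Lambda=c(\log n)^{1/b}$, with $c$ so small that $\|V_\Lambda f\|_{\mathcal H}\le Cn^{1/4}\|f\|_2$. Then take $m=s+d$, $\theta=V_\Lambda\log z$ and $J'=V_\Lambda J$.

*Decomposition of one step.* Let $G_k=A^*(y_k/y-1)$. Then $\|G_k\|_{\mathcal H}^2\le CD_k$, and
$$\langle G_k,f\rangle_{\mathcal H}=\int(u_k-z)f\qquad(f\in\mathcal H).$$
Since $h_k+G_k=A^*\big((y-y_k)^2/(yy_k)\big)$, estimate (6) gives
$$\|h_k+G_k\|_{\mathcal H}\le C(k+1)^{-\gamma}\sqrt{D_k}.$$

Put $f_k=h_k+\zeta_k'$ and $J_k=\log(1+f_k)-f_k$. By (5), $\|J_k\|_{H^m}\le C(D_k+\sigma^2)$. Hence $\sum_{k<n}\|J_k\|_{H^m}\le C$. We can write
$$\log g_k=-G_k+\rho_k+\omega_k,$$
where
$$\rho_k=(h_k+G_k)+\zeta_k'+J_k',\qquad\omega_k=J_k''+\log g_k-\log(1+f_k).$$

Pointwise, $|\omega_k|\le|J_k''|+C|\zeta_k''|$. So for $k\le n$ the function $\psi_k=\sum_{i<k}\omega_i$ satisfies
$$\|\psi_k\|_2\le C\varepsilon,\qquad\|\psi_k\|_\infty\le C\sqrt\varepsilon.\tag{11}$$
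The remaining errors satisfy
$$\Sigma:=\sum_{k<n}\|\rho_k\|_{\mathcal H}\le CK+C\sum_{k<n}(k+1)^{-\gamma}\sqrt{D_k}.\tag{12}$$

*Energy estimate.* Put $w_k=\log u_k-\theta-\psi_k$. Then $w_0=-\theta$ and $w_{k+1}=w_k-G_k+\rho_k$, so $w_k\in\mathcal H$. By convexity of $\phi\mapsto D(z|e^\phi)$, together with (i) and (11),
$$\langle G_k,w_k\rangle_{\mathcal H}\ge E_k-D(z|e^{\theta+\psi_k})\ge F_k-C\varepsilon^2 .$$
Therefore, with norms taken in $\mathcal H$,
$$\|w_{k+1}\|^2+2F_k\le\|w_k\|^2+C\varepsilon^2+CD_k+2\|w_k\|\|\rho_k\|+2\|\rho_k\|^2 .$$
Sum over $k$, and absorb the cross term using $W=\max_{k\le n}\|w_k\|_{\mathcal H}$. This gives
$$W^2+\sum_{k<n}F_k\le C(K+\Sigma)^2.\tag{13}$$

*Closing the estimate.* By (9) and (13),
$$\sum_{k<n}(k+1)D_k=\sum_{k<n}\sum_{j=k}^{n-1}D_j\le C(K+\Sigma)^2.$$
Apply Cauchy–Schwarz to the terms $k\ge k_1$ in (12). We get
$$\Sigma\le CK+Ck_1+Ck_1^{-\gamma}(K+\Sigma),$$
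with $C$ independent of $k_1$. Choosing a large fixed $k_1$ gives $\Sigma\le CK$. Hence $W\le CK$, and (9) and (13) give
$$kF_k\le C\sum_{i<k}F_i\le Cn\varepsilon^2.$$
This proves (10).

### Step 4: proof of (10) when $\varepsilon<n^{-1/2}$

We are now in case (M) with $s>b$. Let $\phi_k=\log(u_k/z)$. Let $\bar\phi_k$ be the same quantity for the exact data $y$, which are also $(n,\varepsilon)$-accurate.

Apply Step 3 with $n^{-1/2}$ in place of $\varepsilon$. For $1\le k\le n$ it gives
$$\phi_k=w_k+\psi_k,\qquad\|w_k\|_{H^b}\le C,\qquad\|\psi_k\|_\infty\le Cn^{-1/4},\qquad E_k\le C/k.$$
So $\phi_k$ is bounded, $E_k\asymp\|\phi_k\|_2^2$, and $\|w_k\|_2\le Ck^{-1/4}$. By interpolation, after decreasing $\gamma$,
$$\|\phi_k\|_\infty+\|\bar\phi_k\|_\infty\le Ck^{-\gamma}\qquad(1\le k\le n).\tag{14}$$
This allows us to linearize the iteration at $z$.

*The linear part.* Put $Qf=A(zf)/y$ and $P=A^*Q$. In this step $\|\cdot\|$ is the norm of $L^2(z\,dx)$. On this space $P$ is self-adjoint, and $0\le P\le I$ by Cauchy–Schwarz.

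For $0\le r\le s$, the maps $Q:H^r\to H^{r+b}$ and $P:H^r\to H^{r+2b}$ are isomorphisms, because $z^{\pm1}\in H^s$ and $y^{\pm1}\in H^{s+b}$. By interpolation, $P^\lambda:L^2\to H^{2b\lambda}$ is an isomorphism for $0\le\lambda\le1$. Composing with integer powers of $P$ extends this to $\lambda=\mu:=s/(2b)$. In particular,
$$|f|_s:=\|P^{-\mu}f\|\asymp\|f\|_{H^s}.$$
The spectral theorem gives
$$\|P^\lambda(I-P)^j\|\le C_\lambda(j+1)^{-\lambda}\qquad(\lambda\ge0).\tag{15}$$

*The nonlinear part.* Let $v=e^\phi-1$ and $h=A^*\big(1/(1+Qv)\big)-1$. One exact-data step sends $\phi$ to
$$\phi+\log(1+h)=(I-P)\phi+P\mathcal N(\phi),$$
where
$$P\mathcal N(\phi)=-P(v-\phi)+A^*\frac{(Qv)^2}{1+Qv}+\big(\log(1+h)-h\big).$$
If $\|\phi\|_\infty,\|\phi'\|_\infty\le\varrho$ and $\varrho$ is small, then
$$\|\mathcal N(\phi)-\mathcal N(\phi')\|\le C\varrho\|\phi-\phi'\|,\qquad|\mathcal N(\phi)|_s\le C\varrho|\phi|_s.\tag{16}$$

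For the first bound, note that $Qv\in H^b$ and $h\in H^{2b}$ have norm $O(\varrho)$ and are Lipschitz functions of $\phi\in L^2$. In a Banach algebra, a power series that starts at order two is $O(\varrho)$-Lipschitz on a ball of radius $O(\varrho)$. This handles the last two terms, and $v-\phi$ is handled pointwise.

For the second bound, apply (5) to the three terms in $H^s$, $H^{s+b}$ and $H^{s+2b}$ respectively.

*Exact data.* For an index $k_0$, put
$$\kappa=\sup_{k>k_0}\sum_{i=k_0}^{k-1}\frac{i^{-\gamma}}{k-i}.$$
Then $\kappa\to0$ as $k_0\to\infty$. Below, the constants that multiply $\kappa$ do not depend on $k_0$, and we fix $k_0$ so large that those terms can be absorbed.

Induction on (1) gives $|\bar\phi_{k_0}|_s\le C$. For $k_0\le k\le n$,
$$\bar\phi_k=(I-P)^{k-k_0}\bar\phi_{k_0}+\sum_{i=k_0}^{k-1}(I-P)^{k-1-i}P\mathcal N(\bar\phi_i).$$
By (14)–(16), $|\bar\phi_k|_s\le C+C\kappa\max_{k_0\le i<k}|\bar\phi_i|_s$. Hence $|\bar\phi_k|_s\le C$.

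Now let $k\ge2k_0$, and estimate the same formula in $\|\cdot\|$. Use (15) with $\lambda=\mu$ for the first term, with $\lambda=1+\mu$ for $i<k/2$, and with $\lambda=1$ for $i\ge k/2$. This gives
$$\|\bar\phi_k\|\le Ck^{-\mu}+C\kappa\max_{k/2\le i<k}\|\bar\phi_i\|.$$
Hence $\|\bar\phi_k\|\le Ck^{-\mu}$ for $1\le k\le n$.

*Noisy data.* The recursion for $\phi_k$ has the additional term $e_k=\log g_k-\log(1+h_k)$. This term is the sum of $\log\big(1+\zeta_k'/(1+h_k)\big)$, whose $H^b$ norm is at most $C\sigma$, and a function bounded by $C|\zeta_k''|$. By (15) with $\lambda=1/2$,
$$\sum_{i<k}\|(I-P)^{k-1-i}e_i\|\le C\sigma\sqrt n+C\varepsilon\le C\varepsilon.$$

Each of the first $k_0$ exact steps is Lipschitz in $L^2$ on the uniformly bounded functions involved. So $\|\phi_k-\bar\phi_k\|\le C\varepsilon$ for $k\le k_0$. For $k>k_0$, subtracting the two recursions and using (14)–(16) gives
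$$\|\phi_k-\bar\phi_k\|\le C\varepsilon+C\kappa\max_{i<k}\|\phi_i-\bar\phi_i\|.$$
Thus $\|\phi_k-\bar\phi_k\|\le C\varepsilon$ for all $k\le n$, and $F_k\le C(k^{-s/b}+\varepsilon^2)$. Since $\varepsilon^2\ge n^{-s/b}$, this proves (10). ∎

## 4. Proofs of the rates

### Upper bound in Theorem 3

Write $y^\delta-y=2\sqrt y\,\Delta+\Delta^2$, where $\Delta=\sqrt{y^\delta}-\sqrt y$ satisfies $\|\Delta\|_2\le\delta$. This splits $\zeta(u)$ with $\|\zeta'\|_{\mathcal H}\le C\delta$ and $\|\zeta''\|_\infty\le C\delta^2$. Also $\|y^\delta-y\|_{H^{-t}}\le C\delta$. Hence $y^\delta$ is $(n,\varepsilon)$-accurate whenever $C\sqrt n\,\delta\le\varepsilon\le1$.

Let $\varepsilon_*$ be the claimed rate, and put $n_*=\lceil\varepsilon_*^2/\delta^2\rceil$. Then $\beta_{n_*}\le C\varepsilon_*$, so Proposition 8 gives $E_{n_*}\le C\varepsilon_*^2$.

We have $\|\tilde g-1\|_\infty\le C\delta$ and the identity
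$$D(\tilde z|u)=\int\tilde g\Big(z\log\frac zu-z+u\Big)+D(\tilde z|z)+\int(1-\tilde g)(u-z).$$
It follows that $D(\tilde z|u_{n_*})\le C\varepsilon_*^2$. By (2) and (3),
$$(k_\delta-n_*)(\tau-1)\delta^2\le C\varepsilon_*^2,$$
so $k_\delta\le Cn_*$.

The stopping criterion gives $\|\sqrt{y_{k_\delta}}-\sqrt y\|_2\le(1+\sqrt\tau)\delta$, and hence $D_{k_\delta}\le C\delta^2$. Proposition 8 with $n=\max(n_*,k_\delta)$ now gives $E_{k_\delta}\le C\varepsilon_*^2$. ∎

### Upper bounds in Theorem 4

Let $\xi=\nu-y$, and write $[\,\cdot\,]_q$ for the $L^q$ norm of a random variable.

For continuous $f$, the measure $f\xi$ is an average of independent centered random elements of the Hilbert space $H^{-t}$. Point masses are bounded in this space. The Rosenthal inequality [Pi, Theorem 4.1] states that, for independent centered Hilbert-valued $X_i$ and $q\ge2$,
$$\Big[\big\|\textstyle\sum X_i\big\|\Big]_q\le C_q\Big(\big(\textstyle\sum\mathbb E\|X_i\|^2\big)^{1/2}+\big[\max\|X_i\|\big]_q\Big).$$
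Therefore
$$\big[\|f\xi\|_{H^{-t}}\big]_q\le C_q\big(\|f\|_2N^{-1/2}+\|f\|_\infty N^{-1}\big).\tag{17}$$
Moreover, $\|1/Au\|_{H^t}\le C$ for $u\in U$. Hence
$$\sup_{u\in U}\Big|\int\frac f{Au}\,d\xi\Big|\le C\|f\xi\|_{H^{-t}}.\tag{18}$$

Let $\Pi$ be the Fourier projection onto $|j|\le\Lambda$. Split $\zeta(u)$ into
$$\zeta'=A^*\Pi(\xi/Au),\qquad\zeta''(x)=\int\frac{(I-\Pi)a_x}{Au}\,d\xi .$$
Define
$$Z_0^2=\sum_{|j|\le\Lambda}\|e^{2\pi ij\cdot}\,\xi\|_{H^{-t}}^2,\qquad Z(x)=\big\|\big((I-\Pi)a_x\big)\xi\big\|_{H^{-t}}.$$
By (18), $\|\zeta'\|_{\mathcal H}\le CZ_0$ and $|\zeta''|\le CZ$, simultaneously for all $u\in U$. Also $\|\xi\|_{H^{-t}}\le Z_0$. So $\nu$ is $(n,\hat\varepsilon_n)$-accurate, where
$$\hat\varepsilon_n=\beta_n+C\sqrt n\,Z_0+Cn\|Z\|_2+(Cn\|Z\|_\infty)^2 .$$
Proposition 8 gives
$$\|u_n-z\|_1\le C\hat\varepsilon_n,\qquad\|u_k-z\|_1^2\le C(\hat\varepsilon_n^2+nD_k)\quad(k\le n).\tag{19}$$

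When $\hat\varepsilon_n>\varepsilon_0$, these bounds hold trivially, since $\|u_k-z\|_1\le2$. The iterates are defined on this event too: Cauchy–Schwarz gives $y_{k+1}\ge y_k/N>0$ at every sample point.

**Part (c).** Take $\Lambda=(\log N)^{2/b}$. Then $\|Z\|_\infty\le C\|(I-\Pi)p\|_\infty\le CN^{-2}$. By (17), $[\sqrt n\,Z_0]_2\le CN^{-\alpha/2}\Lambda^{d/2}$. Hence $[\hat\varepsilon_n]_2\le C(\log N)^{-s/b}$, and (19) proves (c).

**Part (a).** Let $n_*$ be the index in (a), and put $\varepsilon_*=N^{-s/(2s+2b+d)}$. For $n_*\le n\le2N$, take $\Lambda=n^{1/(2b)}$ and put
$$\vartheta_n=\sqrt{n\Lambda^d/N}\le C(n/n_*)\varepsilon_*.$$
Splitting $\delta_x=\Pi\delta_x+(I-\Pi)\delta_x$ gives
$$\|(I-\Pi)a_x\|_2\le C\Lambda^{-b}\|\Pi\delta_x\|_2+C\|(I-\Pi)\delta_x\|_{H^{-b}}\le C\Lambda^{d/2-b}.$$
Also $\|(I-\Pi)a_x\|_\infty\le C\|a_x\|_{H^t}\le C$. By (17), Minkowski's inequality and $n\le 2N$,
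$$[\sqrt n\,Z_0]_q+\sup_x[nZ(x)]_q+\big[n\|Z\|_2\big]_q\le C_q\vartheta_n .$$

The function $Z$ is Hölder continuous with a deterministic constant, since $|Z(x)-Z(x')|\le C\|a_x-a_{x'}\|_{H^t}$. A grid with $N^C$ points therefore approximates its maximum to within $N^{-2}$. Thus
$$\big[n\|Z\|_\infty\big]_q\le C_qN^{C/q}\vartheta_n.$$
For large $q$ we have $N^{C/q}\varepsilon_*\le1$. Consequently, for every $q$,
$$[\hat\varepsilon_n]_q\le C_q(n/n_*)^2\varepsilon_*\qquad(n_*\le n\le2N).\tag{20}$$
Taking $n=n_*$ in (19) and (20) proves (a).

**Part (b).** Put
$$\lambda=1+\sum_{i\ge0:\ 2^in_*\le2N}8^{-i}\,\hat\varepsilon_{2^in_*}/\varepsilon_* .$$
By (20), every moment of $\lambda$ is bounded. The event $\hat\varepsilon_{n_*}>\varepsilon_0$ has probability $O(\varepsilon_*^2)$, so we may discard it.

Off this event, Lemma 7 shows that $\log(y/y_k)$ is uniformly bounded for all $k$. Under $y$ it has mean $D_k$ and variance at most $CD_k$. Condition on $\nu$ and apply Bernstein's inequality. With probability at least $1-1/N$,
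$$\Big|\int\log\frac y{y_k}\,d\nu'-D_k\Big|\le\tfrac12D_k+C\frac{\log N}N\qquad\text{for all }k\le N.$$

Note that $n_*^{d/(2b)}/N\asymp\varepsilon_*^2/n_*$, and that this quantity dominates $(\log N)/N$. Proposition 8 gives $D_{n_*}\le C\lambda^2\varepsilon_*^2/n_*$. Comparing the criterion at $\hat k$ and at $n_*$, we obtain
$$D_{\hat k}+\hat k^{d/(2b)}/N\le C\lambda^2\varepsilon_*^2/n_* .$$

Let $n=2^in_*$, with $i\ge0$ minimal such that $n\ge\hat k$. Then $n\le2N$ and $2^i\le C\lambda^{4b/d}$. By (19),
$$\|u_{\hat k}-z\|_1^2\le C(64^i+2^i)\lambda^2\varepsilon_*^2\le C\lambda^{2+24b/d}\varepsilon_*^2.$$
Taking expectations proves (b). ∎

### Lower bounds

These are standard; see [T, Chapter 2] for the testing lemmas.

For an integer $\Lambda$, the densities $z_0=1$ and $z_1=1+c\Lambda^{-s}\cos(2\pi\Lambda x_1)$ belong to $\mathcal Z$, and their $L^1$ distance is of order $\Lambda^{-s}$. The divergence $D(Az_0|Az_1)$ is at most $C\Lambda^{-2s-2b}$ in case (M), and at most $Ce^{-c\Lambda^b}$ in case (S).

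Choose $\Lambda$ minimal so that this bound is at most $\delta^2$. Then $y^\delta=Az_0$ is admissible for both densities, which gives the lower bounds in Theorem 3. With $c/N$ in place of $\delta^2$, Le Cam's lemma gives the lower bound for Theorem 4(c).

For Theorem 4(a) and (b), take an integer $\Lambda\asymp N^{1/(2s+2b+d)}$. Let $\chi$ be the $\lceil b/2\rceil$-fold Laplacian of a nonzero function in $C_c^\infty((0,1)^d)$. The densities
$$1+c\Lambda^{-s}\sum_{i\in\{0,\dots,\Lambda-1\}^d}\pm\chi(\Lambda x-i)$$
belong to $\mathcal Z$. Since $\|\chi(\Lambda\,\cdot)\|_{H^{-b}}^2\le C\Lambda^{-2b-d}$, changing one sign changes the law of the sample by at most $Cc^2$ in relative entropy. Assouad's lemma gives an $L^1$ risk of order at least $\Lambda^{-s}$. ∎

## 5. Proof of Proposition 5

Let $\mathcal P$ be the set of kernels $p=1+2\sum_{j\ge1}p_j\cos2\pi jx$ with $0\le p_j\le4^{-j}$. It is compact in the uniform norm. Its elements are analytic and at least $1/3$.

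We first show that $u_k\not\to z$ when $p\in\mathcal P$ is a trigonometric polynomial with $p_1>0$. The functions $h_k=g_k-1$ then lie in a fixed finite-dimensional space of trigonometric polynomials, and
$$\sum_k\|h_k\|_\infty^2\le C\sum_kD_k<\infty.$$
The real trigonometric polynomial $g_0=A^*Az$ is nonconstant, so it has a complex zero $x_0$. Fix a horizontal strip of finite width containing $\mathbb R$ and $x_0$ in its interior. For large $k_0$, the series $\sum_{k\ge k_0}(\log(1+h_k)-h_k)$ converges uniformly on this strip.

Suppose that $u_k\to z$ in $L^1$. Then $\sum_k\log(1+h_k)$ converges in measure on $\mathbb T$, and therefore so does $\sum_kh_k$. By finite dimensionality, $\sum_kh_k$ converges uniformly on the strip. Hence $u_k=\prod_{i<k}g_i$ converges uniformly there. By the identity theorem, the limit is the entire extension of $z$. The limit vanishes at $x_0$, but $e^{\cos2\pi x}$ has no complex zeros. This is a contradiction.

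Each $u_k$ depends continuously on $p$. So for every integer $M$, the set
$$\{p\in\mathcal P:\ \|u_k-z\|_1\le M\epsilon_k\text{ for all }k\}$$
is closed. It misses the dense set of trigonometric polynomials with $p_1>0$, so it is nowhere dense. The sets $\{p_j=0\}$ are also closed and nowhere dense.

By Baire's theorem, some $p\in\mathcal P$ avoids all these sets. For this kernel $A$ is injective, and the trigonometric polynomial $\log z$ lies in the range of every $(A^*A)^\mu$. ∎
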